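\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{defi}[theorem]{Definition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\numberwithin{equation}{section}

\newcommand{\Pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Mc}{\mathcal{M}_{n,d}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\TV}{d_{\rm TV}}
\newcommand{\Flo}{F_{\rm lo}}
\newcommand{\Fhi}{F_{\rm hi}}
\newcommand{\bm}{\mathbf{m}}

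\title{Adjacency matrices of random regular digraphs:\\ the sharp singularity probability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p_{n,d}$ be the probability that the adjacency matrix of a uniformly random $d$-regular directed graph on $n$ vertices is singular. We prove that
$p_{n,d}=(1+o(1))\,d!\,(1-1/d)^d\,n^{2-d}$ for every fixed $d\ge3$, and more generally for $3\le d\le c\ln n/\ln\ln n$. In this range almost every singular matrix has two equal rows or two equal columns. We also show that $\ln(1/p_{n,d})$ has order $d\ln n$ for $3\le d\le n^c$, and that $p_{n,d}\le Ce^{-cd}/n$ for all $3\le d\le n/2$. The main tool is an entropy inequality for null vectors modulo a prime of size close to $n^{d-1}$.
\end{abstract}

\noindent{\small {\bf AMS 2010 Classification:} 60B20, 60C05, 05C80, 15B52.}

\noindent{\small {\bf Keywords:} Adjacency matrices, entropy, finite fields, invertibility, Littlewood--Offord theory, random regular digraphs, singularity, sparse matrices}

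\tableofcontents

\section{Introduction}

Let $\Mc$ be the set of $n\times n$ matrices with entries $0$ and $1$ whose row and column sums all equal $d$. Its elements are the adjacency matrices of $d$-regular digraphs on $n$ labeled vertices, with loops permitted and without multiple edges. We equip $\Mc$ with the uniform measure and study
$$
p_{n,d}:=\Pp\{M\in\Mc:\ M\text{ is singular}\}.
$$
Exchanging zeros and ones shows that $p_{n,d}=p_{n,n-d}$ for $0<d<n$, so we assume $3\le d\le n/2$.

Cook \cite{Cook} proved that $p_{n,d}=O(d^{-c})$ for $d\ge C\ln^2n$. Litvak, Lytova, Tikhomirov, Tomczak-Jaegermann and Youssef \cite{LLTTY} obtained
$$
p_{n,d}\le C\ln^3d/\sqrt d\qquad\text{for }\ C\le d\le cn/\ln^2n,
$$
and in \cite{LLTTY2} they lowered the power of the logarithm to two. For fixed $d$, the convergence $p_{n,d}\to0$ was established by Huang \cite{Huang} and M\'esz\'aros \cite{Mes}; see also Nguyen and Wood \cite{NW}. Huang's bound is polynomial in $n$, and Nguyen and Pan \cite{NP} improved it to $n^{-1/3+o(1)}$. At the other end of the range, Jain, Sah and Sawhney \cite{JSS} proved that for every $\lambda>0$ there is $c_\lambda>0$ with
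\begin{equation}\label{JSS}
p_{n,d}\le2e^{-c_\lambda n}\qquad\text{for }\ \lambda n\le d\le n/2 .
\end{equation}
Recent related work treats shifted matrices of fixed degree \cite{HH}, large corank in the dense case \cite{LYY}, and dense undirected graphs \cite{SWYY}.

Nguyen and Pan \cite{NP} suggested the following answer for fixed degree.

\smallskip
{\it For fixed $d\ge3$, the probability $p_{n,d}$ has order $n^{2-d}$, and singularity is mainly caused by two equal rows or two equal columns.}
\smallskip

Our main theorem confirms this and identifies the constant.

\begin{theoremA}
There is an absolute constant $C$ such that for all $3\le d\le n/2$,
$$
\Big|\,p_{n,d}-d!\Big(1-\frac1d\Big)^dn^{2-d}\Big|\le\Big(\frac{(d\ln n)^C}{n}\Big)^{d-1}.
$$
\end{theoremA}

For example, $p_{n,3}=\frac{16}{9n}+O(n^{-2}\ln^Cn)$. Theorem~A is informative up to $d=n^c$. For larger degrees we prove a bound which extends \eqref{JSS} to $d=o(n)$, where the earlier estimates were polynomial in $d$.

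\begin{theoremB}
There are absolute constants $c,C>0$ such that $p_{n,d}\le e^{-cd}$ whenever $C\ln n\le d\le n/2$.
\end{theoremB}

\begin{corC}
There are absolute constants $c,C>0$ for which the following holds.
\begin{itemize}
\item[(i)] $p_{n,d}=(1+o(1))\,d!\,(1-1/d)^dn^{2-d}$, uniformly in $3\le d\le c\ln n/\ln\ln n$.
\item[(ii)] $n^{-d}\le p_{n,d}\le n^{-d/4}$ for $3\le d\le n^c$ and $n\ge C$. If moreover $d=n^{o(1)}$, then $\ln p_{n,d}=-(1+o(1))(d-2)\ln n$.
\item[(iii)] $p_{n,d}\le Ce^{-cd}/n$ for all $3\le d\le n/2$.
\end{itemize}
\end{corC}

In particular, the maximum of $p_{n,d}$ over $3\le d\le n-3$ has order $1/n$. The event of two equal rows suggests that $\ln(1/p_{n,d})$ always has order $d\ln(n/d)$. We do not prove this for $n^c\le d=o(n)$; there Theorem~B falls short of it by the factor $\ln(n/d)$ in the exponent.

\smallskip

We now describe the proofs. As in \cite{Huang,Mes,NP}, we reduce $M$ modulo a prime $p$ and count null vectors, aiming at a bound $O(1/p)$. Those papers group vectors according to how often each residue occurs, and this has been carried out for $p\le n^{1/3-o(1)}$. We need $p\gg n^{d-2}$, when a typical vector has almost no repeated coordinates. Moreover, the expected size of the kernel is then huge because of equal rows.

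We count null vectors only after fixing all but $m$ rows, where $m=n/(d\ln n)^{O(1)}$. These $m$ rows have disjoint supports, and we repartition the union of the supports at random. This is a many-row version of the shuffling in \cite{Cook,LLTTY}. The probability that a random partition annihilates a vector is a function of the vector whose Fourier coefficients can be written down exactly. Its low-degree part has an exactly computable average over the kernel of the fixed rows. Its high-degree part is small outside an exponentially small set of vectors.

To show that null vectors avoid this set, we prove that they have nearly maximal entropy. The underlying inequality, Theorem~\ref{entropy}, is in the spirit of the entropy inequalities of Backhausz and Szegedy \cite{BS} and of the large deviation estimate in \cite{Huang}, but it allows alphabets much larger than $n$. Its proof uses Shearer's inequality \cite{CGFS}, the pinning argument of Montanari \cite{Mon} and of Raghavendra and Tan \cite{RT}, and Marton's coupling \cite{Marton}.

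For Theorem~B we pair the rows in two interlaced ways on two halves of the columns, a device taken from \cite{JSS}. This makes the partial sums of the rows conditionally independent. We then adapt the swapping argument of Kahn, Koml\'os and Szemer\'edi \cite{KKS}. Row pairings and swapping were also combined, for dense matrices, in \cite{LYY}.

\smallskip

Section~\ref{s:graphs} collects the properties of random digraphs that we need. Section~\ref{s:entropy} contains the entropy inequality. Theorem~A is proved in Section~\ref{s:sparse}, and Theorem~B and Corollary~C in Section~\ref{s:dense}.

\section{Expansion properties of random digraphs}\label{s:graphs}

\subsection{Notation and preliminaries}

The letters $c,C$ denote positive absolute constants whose values may vary. We assume that $n$ is sufficiently large, and $o(1)$ refers to $n\to\infty$, uniformly in $d$. We write $R_i$ both for the $i$-th row of $M$ and for its support. For a set $\Phi$ of positions, $\Phi\subset M$ means that $M$ has ones at all of them.

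Put $\La=d\ln n$. In Sections~\ref{s:stop}, \ref{s:equal}, \ref{s:entropy} and \ref{s:sparse} we assume that $n\ge\La^{1000}$, and we set
\begin{equation}\label{param}
\kappa=\La^{-7},\qquad\eta=\La^{-15},\qquad m_0=\lfloor\eta^6n\rfloor .
\end{equation}
In those sections we also fix a prime $p$ with
\begin{equation}\label{prime}
\tfrac12(\La^{-770}n)^{d-1}\le p\le(\La^{-770}n)^{d-1},
\end{equation}
and kernels are taken over $\F=\F_p$. Note that $p>d$, that $d,\ln n,\ln p\le\La$, and that $\La\to\infty$. We write $Z_r=\{z\in\F^r:\sum_iz_i=0\}$.

We use McKay's enumeration formula \cite{McKay}. Suppose that the row sums $s_i$ and the column sums $t_j$ are at most $d$ and have common total $S$, where $d^4=o(S)$. Then the number of $0/1$ matrices with these sums is
\begin{equation}\label{mckay}
\frac{S!}{\prod s_i!\prod t_j!}\exp\Big(-\frac{\sum s_i(s_i-1)\sum t_j(t_j-1)}{2S^2}+O\Big(\frac{d^4}S\Big)\Big).
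\end{equation}

The next lemma is a standard application of the simple switching.

\begin{lemma}\label{spread}
Let $\Phi,\Phi'$ be disjoint sets of positions with $\Pp(\Phi\subset M)>0$, and suppose that $t=|\Phi|+|\Phi'|<nd-2d^2$. Then
$$
\Pp(\Phi'\subset M\mid\Phi\subset M)\le\Big(\frac{d^2}{nd-t-2d^2}\Big)^{|\Phi'|}.
$$
In particular, this probability is at most $(2d/n)^{|\Phi'|}$ if $d\le n/8$ and $t\le nd/4$.
\end{lemma}

\begin{proof}
It suffices to treat $\Phi'=\{(i,j)\}$. A matrix containing $\Phi\cup\Phi'$ has at least $nd-t-2d^2$ ones $(k,l)\notin\Phi$ such that its entries $(i,l)$ and $(k,j)$ vanish. Move the ones from $(i,j),(k,l)$ to $(i,l),(k,j)$. The result is a matrix in $\Mc$ containing $\Phi$, and each such matrix arises in at most $d^2$ ways.
\end{proof}

\subsection{Stopping sets}\label{s:stop}

A non-empty set $K$ of rows is a {\it stopping set} if no column has exactly one $1$ in the rows of $K$. Stopping sets of columns are defined symmetrically. The support of a non-zero null vector is a stopping set. There are no stopping sets of size one, and those of size two are the pairs of equal rows or columns.

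Let $T_0=R_1\cup\dots\cup R_{m_0}$. We call $K\subset[n]\setminus[m_0]$ a {\it relative stopping set} if no column outside $T_0$ has exactly one $1$ in the rows of $K$. A union of relative stopping sets is again one.

\begin{lemma}\label{stop}
A stopping set of rows with size in $[3,\kappa n]$ exists with probability at most $(\La^8/n)^{d-1}$. A relative stopping set with size in $[\eta m_0,\kappa n]$ exists with probability at most $3e^{-\eta m_0/2}$.
\end{lemma}

\begin{proof}
Put $a=0$ in the first case and $a=m_0$ in the second, and condition on the first $a$ rows. A set of the required kind with $k\le\kappa n$ rows meets at most $t=\lfloor dk/2\rfloor$ columns outside $R_1\cup\dots\cup R_a$. By Lemma~\ref{spread}, the expected number of such sets is at most
\begin{align*}
\binom nk\binom nt\binom{da+t}d^k\Big(\frac{2d}n\Big)^{dk}
&\le\Big(\frac{en}k\Big)^{k+t}\Big(\frac{2ed(a+k)}n\Big)^{dk}\\
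&\le\Big[\Big(15d\Big(1+\frac ak\Big)\Big)^6\frac kn\Big]^{\gamma_k},
\end{align*}
where $\gamma_k=\lceil dk/2\rceil-k\ge dk/6$.

In the first case the expression in square brackets is at most $1/e$, and for $k\le12\ln n$ it is at most $\La^7/n$. Since $\gamma_k\ge d-1$ for $k\ge3$, summation over $k$ gives the first bound. In the second case the expression is at most $(30d)^6\kappa$ if $k\ge m_0$, and at most $(30d)^6\eta$ if $\eta m_0\le k<m_0$. Both numbers are below $1/e$, which gives the second bound.
\end{proof}

We say that a value is {\it dominant} for $x\in\F^n$ if more than $(1-\kappa)n$ coordinates of $x$ are equal to it.

\begin{claim}\label{dominant}
If $M$ has no stopping set of columns of size at most $\kappa n$, then no non-zero $x\in\ker M$ has a dominant value.
\end{claim}

\begin{proof}
Suppose that $\lambda$ is dominant. As $d\kappa<1$, some row meets only coordinates equal to $\lambda$. Hence $d\lambda=0$, so $\lambda=0$, and $\supp x$ is a stopping set of size less than $\kappa n$.
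\end{proof}

\subsection{Equal rows and columns}\label{s:equal}

\begin{lemma}\label{equal}
We have $\Pp(R_1=R_2)=(1+O(d^3/n))\,d!\,(1-1/d)^dn^{-d}$. The probability that $M$ has two equal rows or two equal columns is
$$
d!\,(1-1/d)^dn^{2-d}+O\big((\La^7/n)^{d-1}\big).
$$
\end{lemma}

\begin{proof}
Choose the common support of $R_1$ and $R_2$, and count the remaining $(n-2)\times n$ matrices by \eqref{mckay}. The exponent in \eqref{mckay} equals $-(d-1)^2/2+O(d^3/n)$, both for these matrices and for $\Mc$. Thus
$$
\Pp(R_1=R_2)=\big(1+O(d^3/n)\big)\binom nd\frac{(nd-2d)!}{(nd)!}\,(d!)^2\,(d(d-1))^d,
$$
which gives the first assertion.

Let $X$ be the number of pairs of equal rows plus the number of pairs of equal columns. Then $\E X=n(n-1)\Pp(R_1=R_2)$ and $|\Pp(X\ge1)-\E X|\le\E\binom X2$. Each pair counted by $X$ gives a $2\times d$ or $d\times2$ rectangle of ones, and two such rectangles can be arranged in three ways.
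\begin{itemize}
\item They are disjoint. There are $O(n^{2d+4})$ such configurations, each with $4d$ ones.
\item They come from three equal rows or columns. There are $O(n^{d+3})$ such configurations, each with $3d$ ones.
\item A row rectangle meets a column rectangle. Then they share a $2\times2$ square, so there are $O(n^{2d})$ such configurations, each with $4d-4$ ones.
\end{itemize}
Lemma~\ref{spread} gives $\E\binom X2\le C(2d)^{4d}n^{4-2d}$, and $2d-4\ge d-1$.
\end{proof}

\subsection{Distribution of ones for large degrees}

\begin{lemma}\label{disc}
For every $\gamma\in(0,1/2)$ there are $c_\gamma,C_\gamma>0$ such that, for $C_\gamma\ln n\le d\le c_\gamma n$, the following holds with probability at least $1-e^{-d}$. Any two rows share at most $\gamma d$ ones, and for every $J\subset[n]$ all but at most $\gamma n$ rows satisfy
$$
\big|\,|R_i\cap J|/d-|J|/n\,\big|\le\gamma .
$$
\end{lemma}

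\begin{proof}
By Lemma~\ref{spread}, two rows with $t=\lceil\gamma d\rceil$ common ones exist with probability at most $n^2\binom nt(2d/n)^{2t}\le n^2(4ec_\gamma/\gamma)^{\gamma d}\le e^{-d}/2$.

Suppose that the second property fails, and put $r=\lceil\gamma n/10\rceil$. After replacing $J$ by its complement if necessary, we find $r$ rows that together have $X\ge rd(u+\gamma)$ ones in $J$, where $u=|J|/n$. For fixed rows and fixed $J$, take $t=\lfloor\gamma rd/10\rfloor$. Lemma~\ref{spread} gives $\E\binom Xt\le\binom{r|J|}t((1+\gamma/2)d/n)^t$. Hence
$$
\Pp\big(X\ge rd(u+\gamma)\big)\le\Big(\frac{u+\gamma/2}{u+0.9\gamma}\Big)^t\le e^{-\gamma t/5}.
$$
A union bound over at most $4^n$ choices completes the proof.
\end{proof}

\section{An entropy inequality for null vectors}\label{s:entropy}

\subsection{The inequality and its consequences}

We write $H$ for Shannon entropy, $\mathsf I$ for mutual information and $D(\cdot\|\cdot)$ for relative entropy, all with natural logarithms. Put $\alpha=1-1/d$.

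Let $\pi$ be a probability measure on $Z_d$ which is {\it symmetric}, that is, invariant under permutations of the coordinates. Let $\nu$ be its one-dimensional marginal. Let $\sigma$ be the law of $(X_1,\dots,X_{d-1},-X_1-\dots-X_{d-1})$, where the $X_i$ are independent with law $\nu$. We define
$$
\delta(\pi)=\TV(\pi,\sigma).
$$
Given $M\in\Mc$ and $x\in\F^n$, order the support of each row uniformly at random, independently for different rows. Let $Y_i\in\F^d$ list the coordinates of $x$ on $R_i$ in this order.

\begin{theorem}\label{entropy}
Let $\La^{-110}\le\eps\le\La^{-10}$ and $0\le k\le n/4$. Let $(M,x)$ be a random element of $\Mc\times\F^n$ whose law is invariant under permutations of the rows $k+1,\dots,n$. Assume that, almost surely, the first $k$ rows have pairwise disjoint supports and $(Mx)_i=0$ for all $i>k$. Then there is an integer $s\in[\eps n,2\eps n]$ such that the conditional law $\pi$ of $Y_{k+s+1}$ given $Y_{k+1},\dots,Y_{k+s}$ satisfies
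$$
H(M,x)+\frac n4\,\E\,\delta(\pi)^2\le\ln|\Mc|+\frac1dH(Y_1,\dots,Y_k)+\eps\La^4n .
$$
\end{theorem}

The proof rests on the following lemma about independent rows.

\begin{lemma}\label{iid}
Let $\eps$ be as above and $b=\lfloor\eps^3n\rfloor$. Let $\pi$ be a symmetric probability measure on $Z_d$. Take $b$ independent vectors with law $\pi$, and let $z\in\F^{bd}$ list all their coordinates in a uniformly random order. Then
$$
\alpha H(z)-bH(\pi)\ge b\big(\delta(\pi)^2/2-6\eps\La\big).
$$
\end{lemma}

We also need to know that $\delta(\pi)$ is small only when $\pi$ is almost uniform or almost a point mass. This is where we use that $d\ge3$ and that $p$ is prime.

\begin{lemma}\label{stable}
Let $\pi$ be a symmetric probability measure on $Z_d$ whose marginal satisfies $\max_a\nu(a)\le1-\kappa/2$. Then $H(\pi)\ge(d-1)\ln p-\La^{10}\delta(\pi)$.
\end{lemma}

The two lemmas are proved at the end of this section. We first derive the consequences used later.

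\begin{cor}\label{count}
Let $I\subset[n]$ with $|I|\le n/4$, and let $B\subset\F^{|I|d}$ be invariant under permutations of the coordinates. If the rows in $I$ have pairwise disjoint supports, with union $T$, let $N_I(M)$ be the number of $x\in\F^n$ such that $x_T\in B$ and $(Mx)_i=0$ for all $i\notin I$. Otherwise put $N_I(M)=0$. Then
$$
\E N_I\le|B|^{1/d}\exp(\La^{-106}n).
$$
In particular, $\E|\ker M|\le\exp(\La^{-106}n)$.
\end{cor}

\begin{proof}
We may assume that $I=[k]$ and $\E N_I>0$. Apply Theorem~\ref{entropy} with $\eps=\La^{-110}$ to a uniformly chosen pair $(M,x)$ among those counted. Then $H(M,x)=\ln(|\Mc|\,\E N_I)$ and $H(Y_1,\dots,Y_k)\le\ln|B|$. The last assertion is the case $I=\emptyset$.
\end{proof}

Let $\cS$ be the set of matrices in $\Mc$ that are singular over $\F$ and have no stopping set, of rows or of columns, of size at most $\kappa n$. Denote by $\Pp_\cS$ the law of $(M,x)$ when $M$ is uniform on $\cS$ and $x$ is uniform on $\ker M\setminus\{0\}$. This law is invariant under permutations of the rows.

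\begin{cor}\label{generic}
Assume that $\Pp(\cS)\ge1/p$. Then, under $\Pp_\cS$,
$$
H(Y_1,\dots,Y_{m_0})\ge m_0\big((d-1)\ln p-\La^{-30}\big).
$$
\end{cor}

\begin{proof}
Apply Theorem~\ref{entropy} with $k=0$ and $\eps=\La^{-90}$. Since $H(M,x)\ge\ln|\Mc|-\ln p$, we get $\E\delta(\pi)^2\le8\La^{-86}$, so $\E\delta(\pi)\le3\La^{-43}$.

Given $Y_1,\dots,Y_s$, the remaining rows are exchangeable. Thus $\nu(a)$ is the conditional expectation of the proportion of coordinates equal to $a$ in $Y_{s+1},\dots,Y_n$. By Claim~\ref{dominant}, it is at most $(1-\kappa)n/(n-s)\le1-\kappa/2$. Lemma~\ref{stable} now gives
$$
H(Y_{s+1}\mid Y_1,\dots,Y_s)=\E H(\pi)\ge(d-1)\ln p-\La^{-30}.
$$
By exchangeability, the same bound holds with any $j\le s$ in place of $s$. As $m_0\le s$, the chain rule finishes the proof.
\end{proof}

\subsection{Proof of the entropy inequality}

The idea is to describe $(M,x)$ in three stages. First we give the matrix after its entries have been scrambled within blocks of rows. Then we give $x$, and finally we undo the scrambling. Knowledge of $x$ makes the last stage cheaper, and this saving pays for the description of $x$.

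\begin{proof}[Proof of Theorem~\ref{entropy}]
{\bf Step 1: choice of $s$.} Let $b=\lfloor\eps^3n\rfloor$ and $h_j=H(Y_{k+j+1}\mid Y_{k+1},\dots,Y_{k+j})$. By exchangeability, $h_j$ is non-increasing, and $0\le h_j\le\La^2$. The interval $[\eps n,2\eps n]$ contains $\lceil\eps^{-2}/2\rceil$ consecutive intervals of length $b$ with integer endpoints. One of them, $[s,s+b]$, satisfies
\begin{equation}\label{pin}
h_s-h_{s+b}\le2\eps^2\La^2 .
\end{equation}
Call $k+1,\dots,k+s$ the {\it seed} rows, and put $\cF=(Y_{k+1},\dots,Y_{k+s})$. Divide the subsequent rows into $N$ consecutive {\it blocks} of $b$ rows, with fewer than $b$ rows left over. Then $n/2\le Nb\le n$.

\smallskip
{\bf Step 2: the encoding.} Let $\omega\in[n]^{n\times d}$ be the array whose $i$-th row is the ordered support of $R_i$. Then $H(\omega,x)=H(M,x)+n\ln d!$. For $t\le N$, rearrange the $bd$ entries of $\omega$ in the $t$-th block by an independent uniform permutation $A_t$. Call the resulting array $\tau$. Each symbol occurs in $\tau$ exactly $d$ times, so \eqref{mckay} gives
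$$
H(\tau)\le\ln\frac{(nd)!}{(d!)^n}\le\ln|\Mc|+n\ln d!+d^2 .
$$
Let $Y^{(t)}$ and $z_t$ list the values of $x$ along the $t$-th block of $\omega$ and of $\tau$, respectively. Both $z_t$ and $\cF$ are functions of $(\tau,x)$. The pairs $(\omega,(A_t)_t)$ and $(\tau,(A_t)_t)$ determine each other. Therefore
$$
H(\omega,x)+\sum_tH(A_t)\le H(\tau)+H(x\mid\tau)+\sum_tH(A_t\mid z_t,\cF).
$$
Since $A_t$ is independent of $(\omega,x)$,
$$
H(A_t)-H(A_t\mid z_t,\cF)=\mathsf I(A_t;z_t\mid\cF)=H(z_t\mid\cF)-H(Y^{(t)}\mid\cF).
$$

To estimate $H(x\mid\tau)$, let $U$ be the set of columns that occur in a seed row, in a leftover row, or twice in one block. It is a function of $\tau$. By exchangeability, two given ones of a column lie in a common block with probability at most $2b/n$. Hence $\E|U|\le d(s+b)+d^2b\le4d\eps n$.

Regard the first $k$ rows as one more group, next to the $N$ blocks. Every column outside $U$ occurs in exactly $d$ of these groups. Recall Shearer's inequality \cite{CGFS}: if each coordinate of a random vector belongs to at least $d$ sets of a family, then its entropy is at most $1/d$ times the sum of the entropies of its restrictions to these sets. We apply it conditionally on $(\tau,x_U)$, which determines $\cF$, and obtain
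$$
H(x\mid\tau)\le\E|U|\ln p+\frac1dH(Y_1,\dots,Y_k)+\frac1d\sum_tH(z_t\mid\cF).
$$
All blocks have the same joint law with $\cF$. Combining the last estimates, we get
\begin{equation}\label{encode}
\begin{split}
H(M,x)\le{}&\ln|\Mc|+\frac1dH(Y_1,\dots,Y_k)+5\eps\La^2n\\
&-N\big(\alpha H(z_1\mid\cF)-H(Y^{(1)}\mid\cF)\big).
\end{split}
\end{equation}

\smallskip
{\bf Step 3: passing to independent rows.} For $j\le b$, let $\pi_j$ be the conditional law of $Y_{k+s+j}$ given $\cF$ and the earlier rows of the first block. By \eqref{pin},
$$
\E D(\pi_j\|\pi)=h_s-h_{s+j-1}\le2\eps^2\La^2,
$$
so Pinsker's inequality gives $\E\,\TV(\pi_j,\pi)\le\eps\La$. Couple $\pi_j$ and $\pi$ optimally, for $j=1,\dots,b$ in turn. This produces vectors $\widetilde Y_1,\dots,\widetilde Y_b$ which, given $\cF$, are independent with law $\pi$, and which satisfy $\Pp(\widetilde Y_j\ne Y_{k+s+j})\le\eps\La$.

Let $\widetilde z$ be obtained from them by the permutation $A_1$. Each coordinate of $\widetilde z$ differs from the corresponding coordinate of $z_1$ with probability at most $\eps\La$. By Fano's inequality,
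$$
H(\widetilde z\mid z_1)\le bd\,\eps\La\big(\ln(e/(\eps\La))+\ln p\big)\le3\eps\La^3b .
$$
Thus $H(z_1\mid\cF)\ge H(\widetilde z\mid\cF)-3\eps\La^3b$. Also $H(Y^{(1)}\mid\cF)\le b\,\E H(\pi)$. The measure $\pi$ is symmetric and supported on $Z_d$, so Lemma~\ref{iid}, applied given $\cF$, yields
$$
\alpha H(z_1\mid\cF)-H(Y^{(1)}\mid\cF)\ge b\big(\E\delta(\pi)^2/2-6\eps\La-3\eps\La^3\big).
$$
Substituting this into \eqref{encode} proves the theorem.
\end{proof}

\subsection{Proofs of the auxiliary lemmas}

\begin{proof}[Proof of Lemma~\ref{iid}]
Let $A_j$ be the ordered $d$-tuple of positions in $z$ that the $j$-th vector occupies, and let $A=(A_1,\dots,A_b)$. Then $H(z)=bH(\pi)+\mathsf I(A;z)$ and
$$
\mathsf I(A;z)=\sum_{j=1}^b\mathsf I(A_j;z\mid A_{j+1},\dots,A_b).
$$
The $j$-th term is the relative entropy of the law of $(A_j,\dots,A_b,z)$ with respect to the law in which $A_j$ is replaced by a fresh uniform $d$-tuple of positions outside $A_{j+1},\dots,A_b$. Reading $z$ at this $d$-tuple can only decrease relative entropy. So the term is at least $D(\pi\|Q_j)$, where $Q_j$ is the law of $d$ coordinates drawn without replacement from the $jd$ coordinates of $j$ independent vectors with law $\pi$. Hence
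\begin{equation}\label{sumj}
\alpha H(z)-bH(\pi)\ge\sum_{j=1}^b\Delta_j,
\end{equation}
where
$$
\Delta_j:=\alpha D(\pi\|Q_j)-\frac{H(\pi)}d=\sum_{Y\in Z_d}\pi(Y)\ln\frac{\pi(Y)}{Q_j(Y)^\alpha}.
$$
We always have $\Delta_j\ge-\ln p$, and we use this for the at most $2\eps b$ indices $j<\eps b+1$.

Let $j\ge\eps b+1$. Recording which draws come from the same vector gives a partition $\cP$ of $[d]$, and
$$
Q_j=\sum_\cP w_\cP\,\pi_\cP,\qquad\pi_\cP(Y)=\prod_{P\in\cP}\pi_P(Y_P),
$$
where $\pi_P$ is the marginal of $\pi$ on $P$. A draw comes from the same vector as a prescribed earlier draw with conditional probability at most $(d-1)/(jd-d+1)\le1/(j-1)$. Thus $w_\cP\le(j-1)^{-i}$ if $\cP$ has $d-i$ parts. There are at most $d^{2i}$ such partitions.

For $P\in\cP$, define a probability measure on $Z_d$ by
$$
\sigma_P(Y)=p^{1-|P|}\prod_{P'\in\cP,\,P'\ne P}\pi_{P'}(Y_{P'}).
$$
If $\cP$ has $d-i$ parts, then on $Z_d$ we have the identity
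\begin{equation}\label{holder}
\pi_\cP^\alpha=p^{i/d}\,\pi_\cP^{i/d}\prod_{P\in\cP}\sigma_P^{1/d}.
\end{equation}
By H\"older's inequality, $\sum_{Z_d}\pi_\cP^\alpha\le p^{i/d}$.

Since $t\mapsto t^\alpha$ is subadditive, $Q_j^\alpha\le W_0+W_1$ on $Z_d$. Here $W_0=\pi_\cP^\alpha$ for the partition into singletons, and $W_1$ is the sum of $(w_\cP\pi_\cP)^\alpha$ over all other partitions. By \eqref{prime} we have $p^{1/d}\le(\eps^7n)^\alpha$. Also $j-1\ge\eps^4n/2$ and $\alpha\ge2/3$. Therefore
$$
\sum_{Z_d}W_1\le\sum_{i\ge1}\big(d^2(j-1)^{-\alpha}p^{1/d}\big)^i\le\sum_{i\ge1}(2d^2\eps^2)^i\le4d^2\eps^2 .
$$
By \eqref{holder}, $W_0=\prod_{r\le d}\sigma_r^{1/d}$, where $\sigma_r(Y)=\prod_{l\ne r}\nu(Y_l)$ and $\sigma_d=\sigma$. The arithmetic--geometric mean inequality and the symmetry of $\pi$ give
$$
\sum_{Z_d}\sqrt{\pi W_0}\le\frac1d\sum_{r\le d}\sum_{Z_d}\sqrt{\pi\sigma_r}=\sum_{Z_d}\sqrt{\pi\sigma}\le1-\frac{\delta(\pi)^2}2 .
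$$
Using $\ln u\ge2-2u^{-1/2}$ and the Cauchy--Schwarz inequality, we conclude that
$$
\Delta_j\ge2-2\sum_{Z_d}\sqrt{\pi W_0}-2\sum_{Z_d}\sqrt{\pi W_1}\ge\delta(\pi)^2-4d\eps .
$$
This holds for at least $b/2$ indices $j$, and \eqref{sumj} gives the result.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{stable}]
Write $\delta=\delta(\pi)$. If $\delta\ge\kappa/100$, then $\La^{10}\delta\ge d\ln p$ and there is nothing to prove. Assume that $\delta<\kappa/100$, and let $\check\nu(a)=\nu(-a)$. Comparing the last marginals of $\pi$ and $\sigma$, we get
\begin{equation}\label{fixed}
\|\nu-\check\nu^{*(d-1)}\|_1\le2\delta .
\end{equation}
Consequently each number $a=|\widehat\nu(t)|$ satisfies $a-a^2\le a-a^{d-1}\le2\delta$. So $a\le4\delta$ or $a\ge1-4\delta$.

Let $G=\{t\in\F:|\widehat\nu(t)|\ge1-4\delta\}$. For independent $X,X'$ with law $\nu$,
$$
1-|\widehat\nu(t)|^2=\tfrac12\,\E\big|e^{2\pi it(X-X')/p}-1\big|^2,
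$$
so the square root of this quantity is subadditive in $t$. For $t,t'\in G$ we obtain $1-|\widehat\nu(t+t')|^2\le32\delta$, which forces $t+t'\in G$. Thus $G$ is a subgroup of $\F$. If $G=\F$, then Parseval's identity gives $\max\nu\ge\sum_a\nu(a)^2\ge1-8\delta$, contrary to the assumption. Hence $|\widehat\nu(t)|\le1/2$ for all $t\ne0$.

Let $u$ be the uniform measure on $\F$, let $q=\lceil\ln p\rceil$, and put $\mu=\nu^{*d(d-2)}$. By \eqref{fixed} and its reflection,
$$
\|\nu*\mu-\nu\|_1=\|\nu^{*(d-1)^2}-\nu\|_1\le2d\delta .
$$
Therefore $\|\nu*\mu^{*q}-\nu\|_1\le2dq\delta$. Parseval's identity gives $\|\mu^{*q}-u\|_1\le\sqrt p\,8^{-q}\le1/2$. Since $\nu*\mu^{*q}-u=(\nu-u)*(\mu^{*q}-u)$, we get
$$
\|\nu-u\|_1\le2dq\delta+\tfrac12\|\nu-u\|_1 .
$$
So $\TV(\nu,u)\le4\La^2\delta$, and the distance $\delta'$ from $\pi$ to the uniform measure on $Z_d$ is at most $5\La^3\delta$.

Finally, write $\pi=(1-\delta')\pi_0+\delta'\pi_1$, where $\pi_0,\pi_1$ are probability measures and $(1-\delta')\pi_0\le|Z_d|^{-1}$. By concavity, $H(\pi)\ge(1-\delta')H(\pi_0)\ge\ln|Z_d|-\delta'(\ln|Z_d|+1)$. This implies the assertion.
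\end{proof}

\section{Invertibility of sparse adjacency matrices}\label{s:sparse}

In this section we prove Theorem~A. In addition to \eqref{param} and \eqref{prime}, we fix
$$
m=m_0-\lceil2d\eta m_0\rceil,\qquad k_0=\lfloor\La^{-10}m\rfloor,\qquad w=2dk_0 .
$$
We will repeatedly use the estimates
\begin{equation}\label{sizes}
m\ge\frac{m_0}2,\qquad\binom{m_0}m\le\exp(6\La^{-14}m),\qquad\La^{-106}n\le\La^{-15}m,\qquad w\le2\La^{-9}m .
\end{equation}

\subsection{A Littlewood--Offord type result for random partitions}

Partition $[md]$ uniformly at random into $m$ labeled sets of size $d$. For $z\in Z_{md}$, let $f(z)$ be the probability that the coordinates of $z$ sum to zero on each of these sets. Put $F=p^{m-1}f$. For $v\in\F^{md}$, let $\chi_v(z)=e^{2\pi i\langle v,z\rangle/p}$. Means and norms below refer to the uniform measure on $Z_{md}$.

\begin{lemma}\label{partition}
We can write $F=\Flo+\Fhi$, where both functions are real, and are invariant under permutations of the coordinates and under multiplication of $z$ by non-zero scalars. The function $\Flo$ has mean one and is a linear combination of characters $\chi_v$ with $|\supp v|\le w/2$. Moreover,
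$$
\|\Flo\|_2^2\le\|F\|_2^2\le\exp(\La^{-15}m),\qquad\|\Fhi\|_2^2\le\exp(-\La^{-12}m).
$$
\end{lemma}

\begin{proof}
Let $A$ be the $m\times md$ incidence matrix of the partition. Then
$$
F=\frac1p\sum_{y\in\F^m}\E\,\chi_{A^Ty}.
$$
The {\it type} of $y$ is $\bm=(m_a)_{a\in\F}$, where $m_a$ is the number of coordinates equal to $a$. There are $\binom m\bm$ vectors of type $\bm$, and for each of them $A^Ty$ is uniform among the $\binom{md}{d\bm}$ vectors of type $d\bm$.

Two characters $\chi_v,\chi_{v'}$ coincide on $Z_{md}$ exactly when $v-v'$ is constant. Hence the Fourier coefficient of $F$ at $\chi_v$ is $\binom m\bm/\binom{md}{d\bm}$ if $v$ has type $d\bm$, and is zero if $v$ has no type of this form. Let $\Flo$ consist of the terms with $m-\max_am_a\le k_0$, and let $\Fhi$ consist of the others. The structural assertions are then immediate, and $\Flo$ is orthogonal to $\Fhi$.

Since $\binom{md}{d\bm}\ge\binom m\bm^d$, Parseval's identity gives
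$$
\|F\|_2^2\le\sum_\bm\binom m\bm^{2-d},\qquad\|\Fhi\|_2^2\le\sum_{\bm:\ m-\max m_a>k_0}\binom m\bm^{2-d}.
$$
Let $r\ge10p^{1/(d-1)}$ be an integer. There are at most $(e^2pm/j^2)^j$ types with exactly $j$ non-zero entries, and each of them has $\binom m\bm\ge m!/(m-j+1)!\ge(m/e)^{j-1}$. For $r<j\le m$ these types contribute at most
$$
\Big(\frac{e^2pm}{j^2}\Big)^j\Big(\frac em\Big)^{(d-2)(j-1)}\le m^d\Big(\frac{e^dp}{j^{d-1}}\Big)^j\le m^d4^{-j}.
$$
The number of types with at most $r$ non-zero entries is at most $(p(m+1))^r\le e^{2\La r}$. Arranging the entries of a type in decreasing order shows that $\binom m\bm\ge2^{m-\max m_a}$. Therefore
$$
\|F\|_2^2\le e^{2\La r}+m^d4^{-r},\qquad\|\Fhi\|_2^2\le e^{2\La r}2^{-k_0}+m^d4^{-r}.
$$
Take $r=\lceil10p^{1/(d-1)}\rceil\le11\La^{-770}n$ in the first inequality, and $r=\lfloor k_0/(10\La)\rfloor$ in the second.
\end{proof}

From now on we let
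$$
B=\{z\in Z_{md}:\ |\Fhi(z)|>1\}.
$$
This set is invariant under permutations of the coordinates and under non-zero dilations. By Markov's inequality,
\begin{equation}\label{sizeB}
|B|\le|Z_{md}|\exp(-\La^{-12}m).
\end{equation}

\subsection{Shuffling a block of rows}

We select the rows to be shuffled by a rule that the shuffling does not affect. Let $K_*$ be the union of all relative stopping sets of size at most $\kappa n$. Call a column {\it clean} if it has exactly one $1$ in the first $m_0$ rows and no $1$ in the rows of $K_*$. Call a row $i\le m_0$ {\it clean} if all columns in $R_i$ are clean. If there are at least $m$ clean rows, let $I=I(M)$ consist of the first $m$ of them. Their supports are disjoint, and we denote their union by $T$.

Replace the rows in $I$ by any other partition of $T$ into $m$ labeled sets of size $d$. The new matrix belongs to $\Mc$ and has the same $T_0$, the same $K_*$, the same clean columns and the same $I$. So the matrices for which $I$ is defined split into {\it classes}. Within a class, $I$, $T$ and the rows outside $I$ are fixed, and the partition of $T$ is arbitrary. The kernel of every matrix in the class lies in the space
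$$
V=\Big\{x\in\F^n:\ (Mx)_i=0\text{ for all }i\notin I,\quad\sum_{j\in T}x_j=0\Big\},
$$
which depends only on the class.

\begin{defi}\label{good}
A class is {\rm good} if it has the following two properties.
\begin{itemize}
\item[(G1)] If $y\in\F^n$ is constant on $I$ and $y^TM$ is supported on at most $w$ columns, all of them in $T$, then $y=0$.
\item[(G2)] At most $p^{m-1}\exp(-\La^{-13}m)$ vectors $x\in V$ satisfy $x_T\in B$.
\end{itemize}
\end{defi}

If $y$ is constant on $I$, then $y^TM$ is the same for all $M$ in the class. So (G1) is indeed a property of the class.

\begin{lemma}\label{shuffle}
In a good class, the proportion of matrices having a non-zero null vector $x$ with $x_T\notin B$ is at most $3/(p-1)$.
\end{lemma}

\begin{proof}
The annihilator of $V$ consists of the vectors $y^TM$ with $y$ constant on $I$. By (G1), the $n-m+1$ equations defining $V$ are independent, so $|V|=p^{m-1}$. Also by (G1), the annihilator contains no non-zero vector supported on at most $w$ columns of $T$.

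Write $\E_V$ for the average over $x\in V$, with functions evaluated at $x_T$. If $0<|\supp v|\le w$, then $\E_V\chi_v=0$. Such a character also has mean zero on $Z_{md}$, because $w<md$. It follows that
$$
\E_V\Flo=1,\qquad\E_V\Flo^2=\|\Flo\|_2^2 .
$$
A fixed $x\in V$ is a null vector of a uniformly chosen matrix of the class with probability $f(x_T)$. Hence the expected number of null vectors with $x_T\notin B$ equals
\begin{align*}
\E_V[F\,\mathbf 1_{B^c}]&\le\E_V[(\Flo+1)\mathbf 1_{B^c}]\le2+\E_V[\,|\Flo|\,\mathbf 1_B]\\
&\le2+\exp\big((\La^{-15}-\La^{-13})m/2\big)\le3 .
\end{align*}
Here we used the Cauchy--Schwarz inequality, Lemma~\ref{partition} and (G2). One non-zero null vector with $x_T\notin B$ produces $p-1$ of them, and the lemma follows.
\end{proof}

The next lemma shows that the shuffling applies to almost all of $\cS$, unless $\cS$ is already small.

\begin{lemma}\label{typical}
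Assume that $\Pp(\cS)\ge1/p$. Then, with $\Pp_\cS$-probability $1-o(1)$, the set $I$ is defined, the class of $M$ is good, and $x_T\notin B$.
\end{lemma}

\begin{proof}
For events depending only on $M$ we have $\Pp_\cS\le p\,\Pp\le e^\La\Pp$. All probabilities in this proof refer to $\Pp_\cS$.

\smallskip
{\bf The set $I$ is defined.} By Lemma~\ref{stop}, with probability $1-o(1)$ every relative stopping set of size at most $\kappa n$ has size less than $\eta m_0$. A union of two such sets has size at most $2\eta m_0\le\kappa n$, so it again has size less than $\eta m_0$. Hence $|K_*|<\eta m_0$.

By exchangeability, the expected number of rows in $[m_0]$ that share a column with another row in $[m_0]$ is at most $d^2m_0^2/(n-1)=o(\eta m_0)$. So with probability $1-o(1)$ there are at most $\eta m_0$ of them. Among the other rows in $[m_0]$, at most $d|K_*|$ share a column with a row of $K_*$. Thus at most $2d\eta m_0$ rows in $[m_0]$ fail to be clean.

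\smallskip
{\bf Property (G1).} Let $y$ be equal to $\lambda$ on $I$, and let $v=y^TM$ be supported on at most $w$ columns of $T$.

Suppose first that $y$ has a dominant value. Since $d\kappa n+w<n$, some column outside $\supp v$ meets only coordinates with this value. So the dominant value is zero, and $|\supp y|<\kappa n$. The columns outside $T_0$ do not meet the first $m_0$ rows, and $v$ vanishes on them. Hence $\supp y\setminus[m_0]$ is a relative stopping set, and is contained in $K_*$. As the columns of $T$ are clean, $v_j=\lambda$ for every $j\in T$. Since $w<|T|$, we get $\lambda=0$ and $v=0$. Now $y$ is a left null vector with $|\supp y|<\kappa n$, so $y=0$ by the definition of $\cS$.

It remains to exclude vectors without a dominant value. By Corollary~\ref{count} and \eqref{sizes}, with probability $1-o(1)$ we have $|\ker M^T|=|\ker M|\le\exp(2\La^{-15}m)$. For such $M$, the number of $y$ with $|\supp y^TM|\le w$ is at most
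$$
(np)^w\,|\ker M^T|\le\exp(5\La^{-8}m).
$$
After a uniformly random permutation of the rows, a vector without a dominant value is constant on a given set of $m$ rows with probability at most $(1-\kappa)^{m-1}$. By exchangeability, the probability that one of these vectors is constant on some $m$-subset of $[m_0]$ is at most
$$
o(1)+\binom{m_0}m\exp\big(5\La^{-8}m-\La^{-7}(m-1)\big)=o(1).
$$

\smallskip
{\bf Property (G2).} The number of vectors in (G2) is at most $\sum_{I'}N_{I'}(M)$, where $I'$ runs over the $m$-subsets of $[m_0]$. By Corollary~\ref{count}, \eqref{sizes} and \eqref{sizeB}, the expectation of this sum under $\Pp_\cS$ is at most
$$
p\binom{m_0}m|B|^{1/d}\exp(\La^{-15}m)\le p^{m+1}\exp\big(-\La^{-13}m\ln n+7\La^{-14}m\big).
$$
This is $o(1)\,p^{m-1}\exp(-\La^{-13}m)$, and Markov's inequality applies.

\smallskip
{\bf The null vector avoids $B$.} Since $B$ is invariant under permutations, the proportion of elements of $(Z_d)^m$ that belong to $B$ equals
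$$
p^{-m(d-1)}\sum_{z\in B}f(z)=\frac1{|Z_{md}|}\sum_{z\in B}F(z)\le\|F\|_2\exp(-\La^{-12}m/2).
$$
Let $B'\subset(Z_d)^{m_0}$ be the set of arrays in which some $m$ rows form an element of $B$. Let $u$ be the uniform measure on $(Z_d)^{m_0}$. By \eqref{sizes} and Lemma~\ref{partition}, $u(B')\le\exp(-\La^{-12}m/3)$.

By Corollary~\ref{generic}, the law $\mu$ of $(Y_1,\dots,Y_{m_0})$ satisfies $D(\mu\|u)\le\La^{-30}m_0$. Therefore
$$
\mu(B')\le\frac{D(\mu\|u)+\ln2}{\ln(1/u(B'))}=o(1).
$$
Finally, $x_T\in B$ implies that $(Y_1,\dots,Y_{m_0})\in B'$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~A]
If $n<\La^{1000}$, or if $n$ is bounded, the assertion is trivial for large $C$. So the assumptions of the previous sections are in force, and a prime satisfying \eqref{prime} exists by Bertrand's postulate.

We claim that $\Pp(\cS)\le6/(p-1)$. We may assume that $\Pp(\cS)\ge1/p$. By Lemma~\ref{typical}, at least half of the matrices in $\cS$ lie in a good class and have a non-zero null vector with $x_T\notin B$. By Lemma~\ref{shuffle}, such matrices have total probability at most $3/(p-1)$. This proves the claim.

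A matrix that is singular over $\R$ is singular over $\F$. If it has no two equal rows and no two equal columns, then it either belongs to $\cS$ or has a stopping set with size in $[3,\kappa n]$. By Lemma~\ref{stop}, applied to $M$ and to $M^T$,
$$
0\le p_{n,d}-\Pp\{M\text{ has two equal rows or columns}\}\le2\Big(\frac{\La^8}n\Big)^{d-1}+\frac6{p-1}.
$$
Lemma~\ref{equal} and \eqref{prime} complete the proof.
\end{proof}

\section{Invertibility for large degrees}\label{s:dense}

In this section all linear algebra is over $\R$. In view of \eqref{JSS}, it suffices to prove Theorem~B for $C_1\ln n\le d\le c_1n$. The absolute constants $C_1$ and $c_1$ are chosen last.

\subsection{Almost constant null vectors}

We use \cite[Theorem~3.1]{LLTTY} with $\eps=1/10$. It provides $c_0>0$ such that, for $C\le d\le c_0n$, the following holds with probability at least $1-e^{-d/800}$: every set $J$ of at most $c_0n/d$ columns meets at least $0.9\,d|J|$ rows. Denote this event by $\Omega$.

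\begin{lemma}\label{AC}
There is an absolute constant $\kappa_0\in(0,1/3)$ such that, for $C\ln n\le d\le cn$, with probability at least $1-e^{-cd}$ no non-zero left or right null vector of $M$ has $(1-\kappa_0)n$ equal coordinates.
\end{lemma}

\begin{proof}
By symmetry we consider right null vectors. If such a vector exists, then there is a rational one, and it is not constant. Subtracting a constant and rescaling, we obtain an integer vector $z$ with coprime coordinates such that $|\supp z|\le\kappa_0n$ and $Mz$ is constant. Reducing modulo $2$ gives a non-empty set $J$, with $|J|\le\kappa_0n$, for which all the numbers $|R_i\cap J|$ have the same parity.

Fix $J$ of size $k$, and let $k'=\min\{k,\lfloor c_0n/(2d)\rfloor\}$. Fix sets $J'\subset J$ and $J''\subset J^c$ of size $k'$. Let $U$ be the set of rows having exactly one $1$ in $J'\cup J''$. On $\Omega$ we have $|U|\ge1.6k'd$.

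Condition on such a set $U$ and on all entries outside $U\times(J'\cup J'')$. The rows of $U$ that meet $J'$ then form a uniform subset of $U$ of a fixed size $a$. Both $a$ and $|U|-a$ are at most $k'd$, so both are at least $0.6k'd$. The parity condition leaves at most two possibilities for this subset, so its conditional probability is at most $2\cdot2^{-0.6k'd}$. Thus the required probability is at most
$$
\Pp(\Omega^c)+2\sum_{k\ge1}n^k2^{-0.6kd}+2\sum_{k\le\kappa_0n}\binom nk2^{-0.15c_0n}.
$$
This is at most $e^{-cd}$ if $\kappa_0$ is small enough.
\end{proof}

\subsection{A comparison lemma}

The following inequality is of the kind introduced by Hal\'asz \cite{Hal} and used in \cite{KKS,TV}. We include the proof for completeness.

\begin{lemma}\label{lazy}
For every $\beta>0$ there are $\theta\in(0,1/8)$ and $N_0$ with the following property. Let $v_1,\dots,v_\ell$ be real numbers, at least $N_0$ of which are non-zero. Let $\xi_i$ be independent and uniform on $\{0,1\}$. Let $\zeta_i$ be independent, equal to $1$ and to $-1$ with probability $\theta$ each, and to $0$ otherwise. Then
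$$
\sup_a\Pp\Big(\sum\xi_iv_i=a\Big)\le\beta\,\Pp\Big(\sum\zeta_iv_i=0\Big).
$$
\end{lemma}

\begin{proof}
Apply a $\mathbb Q$-linear map $\R\to\mathbb Q$ that vanishes on none of the non-zero values of $\sum\zeta_iv_i$, and clear denominators. This reduces the problem to integers $v_i$. For $u\in\R/\mathbb Z$, put $g(u)=\sum\sin^2(\pi uv_i)$. Take an integer $k\ge2$ and $\theta=1/(16k^2)$. By Fourier inversion, the supremum is at most $\int e^{-g/2}$, while
$$
\Pp\Big(\sum\zeta_iv_i=0\Big)=\int\prod_i\big(1-4\theta\sin^2(\pi uv_i)\big)\,du\ge\int e^{-g/(2k^2)}.
$$

Let $G(t)$ be the measure of $\{g\le t\}$. The function $\sqrt g$ is subadditive, so the $k$-fold sumset of $\{g\le t\}$ lies in $\{g\le k^2t\}$. Since $\int g\ge N_0/2$, the latter set has measure less than one for $t<t_0:=N_0/(2k^2)$. Non-empty compact subsets of the circle satisfy $|A+A'|\ge\min\{1,|A|+|A'|\}$ (see \cite{Kneser}). Hence $G(t)\le G(k^2t)/k$ for $t<t_0$. For $t\ge t_0$ we use $G(t)\le e^{t/4}\int e^{-g/4}$. Therefore
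$$
\int e^{-g/2}=\int_0^\infty\tfrac12e^{-t/2}G(t)\,dt\le\Big(\frac1k+2e^{-t_0/4}\Big)\int e^{-g/(2k^2)}.
$$
It remains to choose $k$, and then $N_0$, large enough.
\end{proof}

\subsection{Proofs of Theorem B and Corollary C}

\begin{proof}[Proof of Theorem~B]
Let $r$ be an even integer in $[\kappa_0n/2000,\kappa_0n/1000]$. Put $\gamma=\kappa_0/10^4$ and $\ell=\lfloor d/4\rfloor$. Choose an absolute constant $\beta\in(0,1)$ such that $2\cdot4^n\beta^{r/2}\le e^{-n}$, and take $\theta,N_0$ from Lemma~\ref{lazy}. Put $q=(1-2\theta)^{\ell/4}$. For $C_1$ large we have $nq\le e^{-cd}\le1/2$.

Let $\cS'$ be the set of singular matrices that satisfy the conclusions of Lemmas~\ref{disc} and \ref{AC}. It is invariant under permutations of the rows. It suffices to show that $\Pp(\cS')\le Ce^{-cd}$.

\smallskip
{\bf Step 1: independent partial sums.} Color the columns $0$ or $1$, independently and uniformly. For $t<n$, let $P_t$ and $P_t'$ be the sets of columns of color $t\bmod2$ in $R_t\setminus R_{t+1}$ and in $R_{t+1}\setminus R_t$, respectively. Suppose that all these sets have at least $\ell$ elements. Independently for each $t$, choose a uniformly random family $\Pi_t$ of $\ell$ disjoint unordered pairs, each having one element in $P_t$ and one in $P'_t$.

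Each pair in $\Pi_t$ defines a simple switching on the rows $t$ and $t+1$. All these switchings involve disjoint sets of entries. They preserve the sizes of all $P_t$ and $P'_t$, and the family $\Pi=(\Pi_t)$ remains a possible choice after any of them. Thus, given the coloring, $\Pi$ and the orbit of $M$ under these switchings, $M$ is uniform on the orbit.

A switching from $\Pi_t$ changes only the $t$-th of the partial sums $S_t=R_1+\dots+R_t$. So, under this conditioning, $S_n$ is fixed and $S_1,\dots,S_{n-1}$ are independent. They have the form
$$
S_t=u_t+\sum_{\{j,l\}\in\Pi_t}\xi_{t,j,l}\,(e_j-e_l),
$$
where $u_t$ is fixed and the $\xi$'s are independent and uniform on $\{0,1\}$. The vectors $S_1,\dots,S_n$ span the row space of $M$.

\smallskip
{\bf Step 2: a typical outcome.} Call $t<n$ {\it flat} for a subspace $W$ if fewer than $N_0$ pairs $\{j,l\}\in\Pi_t$ satisfy $e_j-e_l\notin W$. Call $t<n$ {\it redundant} if $S_t$ lies in the span of the other partial sums. We claim that, given $M\in\cS'$, with probability at least $\kappa_0/4$ the family $\Pi$ is defined and the following holds.
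\begin{itemize}
\item[(a)] For every $J$ with $|J|\le4r$, all but at most $r/2$ of the families $\Pi_t$ have at least $\ell/2$ pairs disjoint from $J$.
\item[(b)] At most $r$ indices are flat for the row space of $M$.
\item[(c)] At least $2r$ indices are redundant.
\end{itemize}

Since $|R_t\cap R_{t+1}|\le\gamma d$, Chernoff's bound shows that $\Pi$ is defined with probability at least $1-ne^{-cd}$. Property (a) then always holds. Indeed, by Lemma~\ref{disc}, for all but $2\gamma n\le r/2$ indices $t$ both $R_t$ and $R_{t+1}$ have at most $d/100$ elements in $J$.

For (b), take a non-zero $x\in\ker M$. By Lemma~\ref{AC}, some union $J$ of level sets of $x$ satisfies $\kappa_0n\le|J|\le(1-\kappa_0)n$: take a largest level set, and add further ones until the size reaches $\kappa_0n$. For all but $2\gamma n$ indices $t$, the set $R_t\setminus R_{t+1}$ has at least $\kappa_0d/2$ elements in $J$, and $R_{t+1}\setminus R_t$ has at least $\kappa_0d/2$ elements in $J^c$. For such $t$, with probability $1-e^{-cd}$, both $P_t\cap J$ and $P'_t\cap J^c$ have at least $\kappa_0d/8$ elements.

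Now draw the pairs of $\Pi_t$ one at a time. Each of the first $\lfloor\kappa_0d/16\rfloor$ pairs joins $J$ to $J^c$ with conditional probability at least $(\kappa_0/16)^2$. Such a pair has $x_j\ne x_l$, so $e_j-e_l$ is not in the row space. Hence (b) fails with probability at most $Cne^{-cd}=o(1)$.

For (c), take a non-zero left null vector $y$. Then
$$
\sum_{t<n}(y_t-y_{t+1})S_t+y_nS_n=0,
$$
so every $t$ with $y_t\ne y_{t+1}$ is redundant. After a uniformly random permutation of the rows, each $t$ has this property with probability at least $\kappa_0$. So with probability at least $\kappa_0/2$ there are at least $\kappa_0(n-1)/2\ge2r$ such indices. This proves the claim.

\smallskip
{\bf Step 3: swapping.} Fix a coloring, a family $\Pi$ satisfying (a), and an orbit. We bound the conditional probability that (b) and (c) hold. For a subspace $W$, put $\rho_t(W)=\Pp(S_t\in W)$.

If $t$ is redundant, the row space is spanned by the other partial sums, and these are independent of $S_t$. So the probability that some redundant $t$ has $\rho_t(\text{row space})\le q$ is at most $nq$. Otherwise, (b) and (c) imply that the row space $W$ is {\it rich}: at most $r$ indices are flat for $W$, and at least $r$ non-flat indices satisfy $\rho_t(W)>q$.

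Fix a rich subspace $W$. Let $Q$ be a set of $r$ non-flat indices with the largest values of $\rho_t(W)$, and put $\rho=\min_{t\in Q}\rho_t(W)>q$. Let $Q'$ consist of $Q$, the flat indices and $n$. Then $|Q'|\le2r+1$, and $\rho_t(W)\le\rho$ for $t\notin Q'$. Introduce vectors
$$
L_t=\sum_{\{j,l\}\in\Pi_t}\zeta_{t,j,l}\,(e_j-e_l),
$$
where the $\zeta$'s are as in Lemma~\ref{lazy} and are independent of everything else. Applying that lemma to the inner products with a generic vector of $W^\perp$, we get
\begin{equation}\label{gain}
\Pp(L_t\in W)\ge\rho/\beta\qquad\text{for }t\in Q .
\end{equation}

Let $W'$ be any subspace of dimension at most $4r$. There is a set $J$ of at most $4r$ coordinates such that no non-zero vector of $W'$ vanishes on $J$. The vectors $e_j-e_l$ with $\{j,l\}\in\Pi_t$ disjoint from $J$ are linearly independent modulo $W'$. By (a), all but at most $r/2$ indices $t$ therefore satisfy
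\begin{equation}\label{odl}
\Pp(L_t\in W')\le(1-2\theta)^{\ell/2}=q^2 .
\end{equation}

Condition on a realization of $S_1,\dots,S_n$ that spans $W$, and on the event that $L_t\in W$ for all $t\in Q$. Start with $W'=\spn\{S_t:t\in Q'\}$, and repeat the following step $r/2$ times: choose an unused $t\in Q$ satisfying \eqref{odl}, reveal $L_t$, and adjoin it to $W'$. By \eqref{gain} and \eqref{odl}, each step fails to increase the dimension with probability at most $q$. So with probability at least $1/2$ we obtain a set $Q_1\subset Q$ of size $r/2$ such that the vectors $L_t$, $t\in Q_1$, are independent modulo $\spn\{S_t:t\in Q'\}$.

By the exchange lemma, there is then a set $Q_2\subset[n]\setminus Q'$ of size $r/2$ for which
$$
W(Q_1,Q_2):=\spn\big(\{L_t:t\in Q_1\}\cup\{S_t:t\notin Q_2\}\big)
$$
equals $W$. The vectors $S_t$ with $t\in Q_2$ lie in $W$ as well, and they are independent of $W(Q_1,Q_2)$. Consequently,
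\begin{align*}
\tfrac12\,\Pp\big(\spn\{S_1,\dots,S_n\}=W\big)
&\le\sum_{Q_1\subset Q,\ Q_2\cap Q'=\emptyset}\Pp\big(W(Q_1,Q_2)=W\big)\,\frac{\prod_{t\in Q_2}\rho_t(W)}{\prod_{t\in Q_1}\Pp(L_t\in W)}\\
&\le\beta^{r/2}\sum_{Q_1,Q_2\subset[n-1]}\Pp\big(W(Q_1,Q_2)=W\big),
\end{align*}
where the sums are over sets of size $r/2$. Summing over $W$, we see that the row space is rich with probability at most $2\cdot4^n\beta^{r/2}\le e^{-n}$.

Together with Step 2, this gives $\frac{\kappa_0}4\Pp(\cS')\le nq+e^{-n}$, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~C]
In the range of (i), the ratio of the error term in Theorem~A to the main term is at most $(\ln n)^{2Cd}/n=o(1)$, provided that $c$ is small.

The upper bounds in (ii) follow from Theorem~A. For the lower bounds, Lemma~\ref{equal} gives $p_{n,d}\ge\Pp(R_1=R_2)\ge n^{-d}$. This is enough for the last assertion of (ii) when $d\to\infty$, and (i) covers bounded $d$.

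Finally, (iii) follows from Theorem~B when $d\ge C'\ln n$ for a large constant $C'$, and from Theorem~A when $d<C'\ln n$.
\end{proof}

\end{document}
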